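\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Prst}{\mathrm{Pr}_{\mathrm{st}}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Mod}{\mathrm{Mod}}
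\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sm}{\mathsf S}
\newcommand{\tsadi}{\mathsf{Ts}}

\begin{document}

\title{A Semiadditive Characterization of $T(n)$-Local Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the $T(n)$-local categories, at every height and every prime, without reference to formal groups or periodic self maps. A presentable stable $p$-local $\infty$-category is $T(n)$-local if and only if it is $1$-semiadditive and $BC_p$ has rank $p^n$ in it, where rank is measured by the vanishing of Schur functors. This gives $\Sp_{T(n)}$ a universal property of the kind sought by Carmeli, Schlank, and Yanovski.

The characterization follows from a dichotomy. In a $1$-semiadditive symmetric monoidal category, either some nonzero finite spectrum vanishes, or the action of $\GL_k(\FF_p)$ on $B\FF_p^k$ satisfies no relation that is nontrivial modulo $p$, for any $k$. As an application, a commutative algebra whose power operations of weight $p$ form a finite free module is $T(n)$-local, for a height $n$ determined by the rank of that module.
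\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Overview}
The categories $\Sp_{T(n)}$ are the layers of the finite chromatic filtration of spectra. To define $\Sp_{T(n)}$, one chooses a finite spectrum of type $n$ and inverts a $v_n$-self map, so the definition rests on the periodicity theorem and ultimately on formal groups. None of this is needed at height $0$, where a stable category is rational when the nonzero integers are invertible in it. The goal of this paper is to give a similarly elementary description at every height, using only homotopy orbits of finite groups.

\subsubsection{Higher Semiadditivity}
A stable category is \emph{$1$-semiadditive} when the norm map from homotopy orbits to homotopy fixed points is invertible for every finite group action. It is \emph{$\infty$-semiadditive} when the same holds for colimits and limits over all $\pi$-finite spaces \cite{HL}. Kuhn proved that $\Sp_{T(n)}$ is $1$-semiadditive \cite{kuhn}, and Carmeli--Schlank--Yanovski proved that it is $\infty$-semiadditive \cite{teleambi}.

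In \cite{ambiheight}, the same authors attach a \emph{semiadditive height} to such categories and construct the universal stable $p$-local example of height $n$. It is usually denoted by the Hebrew letter tsadi, and we write it as $\tsadi_n$. They conjectured that $\tsadi_n\simeq\Sp_{T(n)}$, but this is false:
\begin{theorem}[\cite{yuan}]\label{yuan}
The $p$-complete sphere lifts to a commutative algebra in $\tsadi_1$.
\end{theorem}
Further lifts of this kind are constructed in \cite{subramanian}. Some additional axiom is therefore needed. One candidate is \emph{virtual $\FF_p$-orientability}, which asks that the higher Fourier transform of \cite{fourier} be invertible after a faithful extension of scalars. Myers constructs the universal virtually $\FF_p$-orientable category $\widehat{\tsadi}_n$ of height $n$ and records the following:
\begin{con}[Schlank, see \cite{myers}]\label{conj}
$\widehat{\tsadi}_n\simeq\Sp_{T(n)}$.
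\end{con}
As evidence, Myers shows that the power operations in $\widehat{\tsadi}_1$ are those of $\delta$-rings, just as in $\Sp_{T(1)}$. He also reports unpublished work of Burklund on the conjecture at height $1$.

The question behind both conjectures is whether $\Sp_{T(n)}$ can be recognized from semiadditive data alone. The recognition theorems that we know of at general heights start from additional input: they concern Bousfield localizations of spectra at ring spectra \cite{teleambi}, or categories that are already assumed to be chromatically bounded \cite[Section~5]{ambiheight}. We answer the question with a different axiom.

\subsubsection{The Rank of $BC_p$}
The Morava $K$-theory $K(n)_*BC_p$ has dimension $p^n$. This statement has a form that makes sense in any stable $p$-local category. For each $d\ge1$ there is a Schur functor $\Sm_d$, cut out of a tensor power by an idempotent of J.~Smith, that kills a vector space exactly when its dimension is less than $d$ (Section~\ref{smith}). It is a $p$-local substitute for the $d$th exterior power. We abbreviate $\Sm_d(\Sigma^\infty_+BC_p)$ to $\Sm_d(BC_p)$.

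We say that a spectrum $A$ \emph{vanishes} in a presentable stable category $\cC$ if $A\otimes Z=0$ for all $Z\in\cC$. We say that $A$ is \emph{faithful} in $\cC$ if $A\otimes Z=0$ only for $Z=0$.
\begin{defn}
$BC_p$ has \emph{rank at most $d$} in $\cC$ if $\Sm_{d+1}(BC_p)$ vanishes in $\cC$. It has \emph{rank $d$} if, in addition, $\Sm_d(BC_p)$ is faithful in $\cC$.
\end{defn}
Let $M(k)$ denote the Steinberg summand of $\Sigma^\infty_+B\FF_p^k$ \cite{MP}. Our main result is the following.
\begin{thmx}[Theorem~\ref{Aproof}]\label{A}
Let $\cC$ be a presentable stable $p$-local category and let $n\ge0$. The following are equivalent:
\begin{enumerate}
\item $\cC$ is $T(n)$-local.
\item $\cC$ is $1$-semiadditive, and $BC_p$ has rank $p^n$ in $\cC$.
\item $\cC$ is $1$-semiadditive, $M(n+2)$ vanishes in $\cC$, and $M(n+1)$ is faithful in $\cC$.
\end{enumerate}
In particular, $\Sp_{T(n)}$ is the universal presentable stable $p$-local $1$-semiadditive category in which $BC_p$ has rank $p^n$.
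\end{thmx}
Conditions (2) and (3) mention only finite groupoids and maps between them. They do not assume $\infty$-semiadditivity, a semiadditive height, or orientability, all of which are therefore consequences. The theorem resembles Deligne's recognition of categories of super representations by the vanishing of Schur functors \cite{deligne}.

\subsubsection{A Dichotomy}
That the spectra in Theorem~\ref{A} have the expected Morava $K$-theory is classical (e.g.\ \cite{welcher,mitchell}). The difficulty is that a $1$-semiadditive category can have a part that no $T(n)$ sees, as Theorem~\ref{yuan} shows. We prove that this part is always of infinite rank, in a strong sense.
\begin{thmx}[Theorem~\ref{Bproof}]\label{B}
Let $\cC$ be a presentably symmetric monoidal stable $p$-local category that is $1$-semiadditive. The following are equivalent:
\begin{enumerate}
\item Some nonzero finite $p$-local spectrum vanishes in $\cC$.
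\item For some $k\ge1$, an element of $\ZZ_{(p)}[\GL_k(\FF_p)]$ that is nonzero modulo $p$ acts by zero on $\one[B\FF_p^k]$.
\end{enumerate}
\end{thmx}
We deduce that, in every $1$-semiadditive category, each summand of $\Sigma^\infty_+B\FF_p^k$ cut out by an idempotent of this group ring annihilates the same objects as a finite spectrum (Theorem~\ref{acyclics}).

The proof of Theorem~\ref{B} plays two facts against each other. First, a relation as in (2) forces the Euler class of the $p$th power character of the circle to be nilpotent on a nonzero finite spectrum. If there were a formal group, this would say that multiplication by $p$ is nilpotent on it. Second, the same relation forces the categorical dimension of $BC_p$, which should be the degree of multiplication by $p$, to be nonzero. A bound on ranks makes these two facts incompatible unless the finite spectrum vanishes.

Several ingredients come from earlier work. Kuhn and Lloyd use Smith's idempotents as a test for rank \cite{KL}. The finite spectrum above is of the kind constructed by Mitchell \cite{mitchell}, and the induction that assembles it from Thom spectra is Arone's \cite{arone}. Our dimension polynomials are those of Knop's interpolation categories \cite{knop}. The relation between Schur functors and exponential growth in characteristic $p$ is a theme of \cite{CEO}.

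\subsubsection{Power Operations}
Let $R$ be a commutative algebra. The weight $p$ part of the free commutative $R$-algebra on one generator is $R[B\Sigma_p]$, so this module classifies the power operations of weight $p$. In the setting of \cite{myers} it is free of rank $2$, on the operations $x^p$ and $\theta(x)$. We show that freeness of this module already determines the chromatic behavior of $R$.
\begin{corx}[Corollary~\ref{Cproof}]\label{C}
Let $\cC$ be as in Theorem~\ref{B}, and let $0\ne R\in\CAlg(\cC)$. Suppose that $S[B\Sigma_p]$ is a free $S$-module of finite rank $b$, for some faithful commutative $R$-algebra $S$. Then
\[b=1+\frac{p^n-1}{p-1}\]
for some $n\ge0$, and $\Mod_R(\cC)$ is $T(n)$-local.
\end{corx}
Finally, we return to the two conjectures above. The first becomes true after a single relation is imposed, and the second reduces to a finiteness statement.
\begin{corx}[Corollary~\ref{Dproof}]\label{D}
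Let $n\ge0$.
\begin{enumerate}
\item $\Sp_{T(n)}$ is the quotient of $\tsadi_n$ by the localizing ideal generated by $M(n+2)$.
\item Conjecture~\ref{conj} holds at height $n$ if and only if $BC_p$ has rank at most $d$ in $\widehat{\tsadi}_n$ for some $d$.
\end{enumerate}
\end{corx}
At height $1$ the condition in (2) is immediate from the Fourier transform, so the conjecture holds there. We claim no priority for this case. This paper does not decide whether the condition in (2) holds for $n\ge2$, and Theorem~\ref{A} does not depend on the answer.

\subsection{Conventions}
\begin{itemize}
\item We say \emph{category} for $\infty$-category. We fix a prime $p$, and all spectra are $p$-local. A \emph{finite} spectrum is a compact one.
\item $\Prst$ is the category of presentable stable $p$-local categories and left adjoints. For $\cC\in\CAlg(\Prst)$ and a space $A$, we write $\one[A]=\Sigma^\infty_+A\otimes\one$.
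\item $F(n)$ is a finite spectrum of type $n$. We take $K(0)=T(0)=\QQ$.
\item A category in $\Prst$ is \emph{$T(n)$-local} if its mapping spectra are. Equivalently, every $T(n)$-acyclic spectrum vanishes in it.
\item All group actions are Borel actions. If a finite group $G$ acts on $Z$ and $e\in\ZZ_{(p)}[G]$ is idempotent, then $eZ$ is the telescope of $e$ on $Z$. It is a natural retract of $Z$, and its formation commutes with colimit-preserving functors.
\end{itemize}

\section{Summands of Classifying Spaces}
In this section we collect the chromatic facts that we need and compute traces on $\one[B\FF_p^k]$. We then introduce the Steinberg and Smith summands. The material is standard.

\subsection{Chromatic Conditions on Categories}\label{conditions}
Being $T(n)$-local, being $1$-semiadditive, and being $\infty$-semiadditive of height $n$ are each equivalent to being a module over an idempotent algebra in $\Prst$ \cite[Section~5]{ambiheight}. The three algebras are $\Sp_{T(n)}$, the category $\cU$ of $1$-commutative monoids in spectra, and $\tsadi_n$. In particular, each property passes from the source to the target of a map in $\CAlg(\Prst)$.

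For $\cC\in\CAlg(\Prst)$ we use two such maps.
\begin{itemize}
\item For a spectrum $A$, let $\cC/A$ be the quotient by the localizing ideal generated by $A\otimes\one$.
\item For a finite spectrum $F$, let $\cC^\wedge_F$ be the quotient by the ideal of objects annihilated by $F$. Since $F$ is a retract of $F\otimes F^\vee\otimes F$, it is faithful in $\cC^\wedge_F$. Moreover, $\cC^\wedge_F=0$ if and only if $F$ vanishes in $\cC$.
\end{itemize}
We use the following three results.
\begin{enumerate}
\item[(i)] A nonzero finite spectrum generates the same thick subcategory as some $F(m)$ \cite{HS}.
\item[(ii)] A $T(h)$-local ring spectrum with trivial $K(h)$-homology is zero. This is the nilpotence theorem \cite{HS}, applied to its tensor product with $F(h)\otimes F(h)^\vee$.
\item[(iii)] A spectrum lies in the localizing subcategory generated by $F(m)$ if and only if it is $T(h)$-acyclic for all $h<m$ \cite{miller}.
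\end{enumerate}

\begin{lemma}\label{local}
A category $\cC\in\Prst$ is $T(n)$-local if and only if $F(n+1)$ vanishes in $\cC$ and $F(n)$ is faithful in $\cC$.
\end{lemma}
\begin{proof}
Suppose $\cC$ is $T(n)$-local. Then $F(n+1)$ vanishes because it is $T(n)$-acyclic. If $F(n)\otimes Z=0$, then $\map(Z,Z)$ is a $T(n)$-local spectrum annihilated by $F(n)$, so $Z=0$.

Conversely, let $A$ be $T(n)$-acyclic. Then $A\otimes F(n)$ is $T(h)$-acyclic for all $h\le n$, so it vanishes in $\cC$ by (iii). As $F(n)$ is faithful, $A$ vanishes in $\cC$.
\end{proof}

\begin{lemma}\label{detect}
Let $Y$ be a retract of $\Sigma^\infty_+BG$ for a finite group $G$.
\begin{enumerate}
\item If $K(h)_*Y=0$, then $Y$ is $T(h)$-acyclic.
\item If $K(h)_*Y\neq0$ and $Y$ vanishes in a $T(h)$-local category $\cC\in\CAlg(\Prst)$, then $\cC=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Sp_{T(h)}$ is $1$-semiadditive, $L_{T(h)}Y$ has a dual $Y^\vee$ in it. For (1), apply (ii) to the ring $Y\otimes Y^\vee$. For (2), let $R=\map(\one,\one)$. Then $Y^\vee\otimes R\simeq\map(Y\otimes\one,\one)=0$ in $\Sp_{T(h)}$. The K\"unneth theorem gives $K(h)_*R=0$, so $R=0$ by (ii).
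\end{proof}

\subsection{Traces and Types}
Let $V=\FF_p^k$. For $x=\sum_g x_gg\in\ZZ_{(p)}[\GL(V)]$, define the polynomial
\[P_x(T)=\sum_{g}x_g\,T^{\dim V^g}.\]
Counting fixed points shows that $P_x(p^h)$ is the trace of $x$ on the permutation representation $\QQ[V^h]$.

\begin{lemma}\label{trace}
Let $\cC\in\CAlg(\Prst)$ be $1$-semiadditive. Then $\one[BV]$ is dualizable, and the trace of $x$ on it is $P_x(t)$, where
\[t=\dim\one[BC_p]\in\pi_0\one.\]
\end{lemma}
\begin{proof}
The functor $A\mapsto\one[A]$ extends to a symmetric monoidal functor on spans of finite groupoids \cite{harpaz,ambiheight}. It takes the span $\mathrm{pt}\leftarrow A\to\mathrm{pt}$ to the cardinality $|A|$, which is additive and multiplicative in $A$. Every object of the span category is self-dual, and the trace of a self map is given by its homotopy equalizer with the identity.

For $g\in\GL(V)$, this equalizer is the fiber of $g-1\colon BV\to BV$. It consists of $p^j$ copies of $(BC_p)^j$, where $j=\dim V^g$. The trace of $g$ is thus $(p|BC_p|)^j$, and the case $k=1$, $g=1$ shows that $t=p|BC_p|$.
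\end{proof}

For a nonzero idempotent $e\in\ZZ_{(p)}[\GL(V)]$, we write $Y_e=e\Sigma^\infty_+BV$.
\begin{proposition}\label{ranks}
The dimension of $K(h)_*Y_e$ over $K(h)_*$ is $P_e(p^h)=\dim e\,\QQ[V^h]$. This number is nondecreasing in $h$, and it is positive for $h\ge k$.
\end{proposition}
\begin{proof}
The case $h=0$ is clear. For $h\ge1$, work with $K(h)$-local modules over the Lubin--Tate spectrum $E_h$. The module $E_h[BC_p]$ is free of rank $p^h$ on generators of even degree, so $t=p^h$. The summand $eE_h[BV]$ is then also finite free and even. Its rank is the trace of $e$, which is $P_e(p^h)$ by Lemma~\ref{trace}. Finally, $V^h$ is a $\GL(V)$-subset of $V^{h+1}$, and it contains a free orbit when $h\ge k$.
\end{proof}
\begin{defn}
The \emph{type} of $Y_e$ is the least $h$ with $K(h)_*Y_e\ne0$.
\end{defn}

\subsection{Steinberg Summands}
Let $e_k\in\ZZ_{(p)}[\GL_k(\FF_p)]$ be the Steinberg idempotent, so that $M(k)=Y_{e_k}$. It generates a lattice in the Steinberg representation $\St_k$. The reduction of this lattice modulo $p$ is simple and projective of dimension $p^{\binom k2}$, and $e_k$ annihilates every other simple module (see \cite{MP}, \cite[Chapter~9]{humphreys}).

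\begin{lemma}\label{steinberg}
For $k\ge1$ we have
\[P_{e_k}(T)=\frac{T+p^k-p^{k-1}-1}{(p-1)(p^2-1)\cdots(p^k-1)}\prod_{i=0}^{k-2}(T-p^i).\]
In particular, $M(k)$ has type $k-1$, and $P_{e_k}(0)\neq0$ when $k\ge2$.
\end{lemma}
\begin{proof}
The number $P_{e_k}(p^h)$ is the multiplicity of $\St_k$ in $\QQ[\mathrm{Hom}(\FF_p^h,V)]$. The maps of rank $j$ form $\binom hj_p$ orbits, each with stabilizer the group $H_j$ that fixes a $j$-dimensional subspace pointwise. The invariants of $\St_k$ under the unipotent radical of a parabolic subgroup form the Steinberg representation of the Levi factor \cite[Chapter~9]{DM}. Hence
\[\St_k^{H_j}\cong\St_j\otimes\St_{k-j}^{\GL_{k-j}(\FF_p)}.\]
This has dimension $p^{\binom j2}$ if $j\ge k-1$, and is zero otherwise. Therefore $P_{e_k}(p^h)=\ell_k(p^h)+\ell_{k-1}(p^h)$, where
\[\ell_j(T)=\prod_{i=0}^{j-1}\frac{T-p^i}{p^{i+1}-1}\qquad\text{satisfies}\qquad \ell_j(p^h)=p^{\binom j2}\binom hj_p.\]
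As this holds for all $h$, we get $P_{e_k}=\ell_k+\ell_{k-1}$, which is the stated formula.
\end{proof}

\subsection{Smith's Schur Functors}\label{smith}
For $d\ge1$, consider the partition
\[\lambda_d=\big((p-1)d,\ (p-1)(d-1),\ \ldots,\ p-1\big)\qquad\text{of}\qquad m=m_d=(p-1)\tbinom{d+1}2.\]
Its first column has hook lengths $pd-1,\ldots,2p-1,p-1$, so it is a $p$-core and the product $h_d$ of all its hook lengths is prime to $p$. Dividing the Young symmetrizer by $h_d$ gives an idempotent $s_d\in\ZZ_{(p)}[\Sigma_m]$, in which the identity has coefficient $1/h_d$ (see \cite[Appendix~C]{ravenel}).
\begin{defn}
For an object $Z$ of a category in $\CAlg(\Prst)$, set $\Sm_d(Z)=s_dZ^{\otimes m}$.
\end{defn}
Since $\lambda_d$ has $d$ rows, $s_d(\QQ^b)^{\otimes m}$ is nonzero exactly when $b\ge d$. So $\Sm_d$ takes a free module of rank $b$ to a free module, which is nonzero exactly when $b\ge d$. Regarding $\Sigma_m$ as the group of permutation matrices, we have $\Sm_d(BC_p)=Y_{s_d}$. By Proposition~\ref{ranks},
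\begin{equation}\label{smithtype}
\text{the type of }\Sm_d(BC_p)\text{ is the least $h$ with }p^h\ge d.
\end{equation}

\begin{lemma}\label{large}
The idempotent $s_d$ annihilates every $\FF_p[\Sigma_m]$-module of dimension less than $(d/11)^m$.
\end{lemma}
\begin{proof}
Because $\lambda_d$ is a $p$-core, $\FF_p[\Sigma_m]s_d$ is a simple module of dimension $m!/h_d$. It embeds in any module that $s_d$ does not annihilate. All hook lengths are less than $pd$, and $m\ge pd^2/4$. Using $m!\ge(m/\mathrm{e})^m$ with $\mathrm{e}=2.718\ldots$, we get $m!/h_d\ge(d/4\mathrm{e})^m\ge(d/11)^m$.
\end{proof}

\section{Relations and Growth}
In this section we show that a single relation on $\one[B\FF_p^k]$ forces all sufficiently large Steinberg and Smith summands to vanish. We first prove a dimension bound for modular representations and then apply it. Semiadditivity plays no role here.

\subsection{Simple Modules That Satisfy a Relation}
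Let $L(\mu)$ be the simple module of highest weight $\mu$ for the algebraic group $\GL_r$ over $\overline\FF_p$. The weight $\mu$ is \emph{restricted} if $0\le\mu_i-\mu_{i+1}<p$ for all $i$. We use two theorems of Steinberg (see \cite[Chapters~2 and~19]{humphreys}).
\begin{itemize}
\item Every simple $\FF_p[\GL_r(\FF_p)]$-module is absolutely simple. After extension of scalars, it is the restriction of some $L(\mu)$ with $\mu$ restricted.
\item Every $L(\nu)$ has the form $\det^c\otimes\bigotimes_iL(\nu_i)^{(i)}$. Here the $\nu_i$ are restricted weights with last entry $0$, and $(i)$ denotes the $i$th Frobenius twist.
\end{itemize}
We embed $\GL_k$ in $\GL_r$ as the upper left block.

\begin{proposition}\label{growth}
Let $x\in\FF_p[\GL_k(\FF_p)]$ be nonzero. There is a constant $C$ such that, for all $r>k$, every simple $\FF_p[\GL_r(\FF_p)]$-module annihilated by $x$ has dimension at most $C^r$.
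\end{proposition}
\begin{proof}
Write the module as $L(\mu)$ with $\mu$ restricted, and set $s=\mu_1-\mu_r$. Then $L(\mu)$ is a subquotient of a tensor product of $s$ exterior powers of the standard representation and a power of the determinant. So $\dim L(\mu)\le2^{rs}$, and it suffices to bound $s$ in terms of $k$ and $p$.

Let $H=\GL_k(\FF_p)$, and let $L(\nu)$ be a composition factor of the restriction of $L(\mu)$ to the algebraic group $\GL_{k+1}$. Then $x$ annihilates $L(\nu)$. We claim that fewer than $|H|$ of the weights $\nu_i$ are nonzero. The argument is that of Bryant and Kov\'acs \cite{BK}.

If $\nu_i\ne0$, then the elements of $\GL_{k+1}(\overline\FF_p)$ that act on $L(\nu_i)^{(i)}$ by scalars form a normal subgroup not containing $\mathrm{SL}_{k+1}(\overline\FF_p)$. This subgroup is central, so it meets $H$ trivially. We can therefore choose $v_i\in L(\nu_i)^{(i)}$ such that the lines spanned by the vectors $gv_i$, for $g\in H$, are distinct. Let $v$ be the tensor product of the $v_i$.

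Suppose there were at least $|H|$ such factors, and fix $g\in H$. To each $g'\neq g$ assign its own factor $i$, together with a functional on it that kills $g'v_i$ but not $gv_i$. On each remaining factor choose a functional that does not kill $gv_i$. The product of these functionals is nonzero on $gv$ and zero on every other $g'v$. Thus the vectors $gv$ are linearly independent, which contradicts $xv=0$. This proves the claim.

Every weight $\beta$ of $L(\nu_i)$ satisfies $|\beta_1-\beta_2|\le k(p-1)$. By the claim, for every weight $\beta$ of $L(\mu)$, the integer $\beta_1-\beta_2$ is a sum of fewer than $|H|$ terms $cp^i$ with $|c|<kp$. Such sums represent at most $(2kpN)^{|H|}$ classes modulo $p^N$. Fix $N$ such that
\[p^{N-1}>(2kpN)^{|H|}.\]
All permutations of $\mu$ are weights of $L(\mu)$, so each difference $\mu_i-\mu_r$ is such a sum. These differences run from $0$ to $s$ in steps of size less than $p$. If $s\ge p^N$, they would take at least $p^{N-1}$ values in the interval $[0,p^N)$, which is impossible. Hence $s<p^N$.
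\end{proof}

\subsection{Vanishing of Large Summands}
\begin{proposition}\label{vanishing}
Let $\cC\in\CAlg(\Prst)$ and $X=\one[BC_p]$. Suppose that $x\in\ZZ_{(p)}[\GL_k(\FF_p)]$ is nonzero modulo $p$ and acts by zero on $X^{\otimes k}=\one[B\FF_p^k]$.
\begin{enumerate}
\item $M(r)$ vanishes in $\cC$ for all sufficiently large $r$.
\item For every $N$ there is a $d$ with the following property. If $Y\in\cC$ has a finite filtration whose graded pieces are $N$ even suspensions of $X$, then $\Sm_d(Y)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $r>k$, let $A_r$ be the quotient of $\ZZ_{(p)}[\GL_r(\FF_p)]$ by the two-sided ideal generated by $x$. This ring acts on $X^{\otimes r}=X^{\otimes k}\otimes X^{\otimes(r-k)}$ in the homotopy category. It is finite over $\ZZ_{(p)}$, so its simple modules are $\FF_p$-vector spaces. They have dimension at most $C^r$ by Proposition~\ref{growth}. Recall that an idempotent that annihilates all simple modules of a ring lies in the Jacobson radical, and so is zero.

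For (1), take $r$ with $p^{\binom r2}>C^r$. Then $e_r$ annihilates every simple $A_r$-module, so $e_r=0$ in $A_r$.

For (2), take $d>11NC$ such that $m=m_d>k$. Let $\Sigma_m$ act on the set $I=\{1,\ldots,N\}^m$ by permuting coordinates, and consider the homomorphism
\[\ZZ_{(p)}[\Sigma_m]\longrightarrow A_m\otimes\mathrm{End}(\ZZ[I]),\qquad\sigma\longmapsto\sigma\otimes\sigma.\]
The target is a matrix ring over $A_m$, and its simple modules have dimension at most $(NC)^m$. By Lemma~\ref{large}, $s_d$ maps to zero.

The object $Y^{\otimes m}$ has a finite $\Sigma_m$-equivariant filtration with associated graded $(\mathrm{gr}\,Y)^{\otimes m}$. This is a sum, indexed by $I$, of even suspensions of $X^{\otimes m}$. No signs arise from permuting even spheres, so the matrix by which $s_d$ acts on this sum is its image under the homomorphism above. Thus $s_d$ kills every graded piece, and $s_dY^{\otimes m}=0$.
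\end{proof}

\section{Euler Classes}
In this section we convert the vanishing of $M(k)$, which is an infinite spectrum, into a statement about a finite spectrum. Again, no semiadditivity is needed.

Let $\chi$ be the standard character of the circle group $\TT$, and let
\[a\colon S^0\longrightarrow S^{\chi^p}\]
be the Euler class of its $p$th tensor power. Fix $\cC\in\CAlg(\Prst)$.
\begin{defn}
A spectrum $Z$, with trivial $\TT$-action, is \emph{Euler-nilpotent in $\cC$} if for some $N$ the map
\[a^N\otimes Z\colon Z\longrightarrow S^{N\chi^p}\otimes Z\]
becomes null in $\Fun(B\TT,\cC)$ after tensoring with $\one$.
\end{defn}
These spectra form a thick subcategory. Indeed, if $a^N$ and $a^{N'}$ are null on two terms of a cofiber sequence, then $a^{N+N'}$ is null on the third.

\subsection{Twisting by a Character}
Let $V=\FF_p^k$ and $G=V\rtimes\GL(V)$, and let $W=\CC[V]$ be the permutation representation of $G$ on the affine space $V$. For a $G$-spectrum $Z$, the group $\GL(V)$ acts on $Z_{hV}$, and we set
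\[\Phi(Z)=e_kZ_{hV}.\]
This functor preserves colimits, and $\Phi(S^0)=M(k)$.

\begin{proposition}\label{twist}
If $M(k)$ vanishes in $\cC$, then $\Phi(S^{jW})$ is Euler-nilpotent in $\cC$ for all $j\ge0$.
\end{proposition}
\begin{proof}
Let $W'=\chi\otimes jW$, a representation of $\TT\times G$, and let $D$ be the Spanier--Whitehead dual of its unit sphere $S(W')_+$. Dualizing $S(W')_+\to S^0\to S^{W'}$ and tensoring with $S^{jW}$ gives a cofiber sequence of $(\TT\times G)$-spectra
\[S^{jW-W'}\longrightarrow S^{jW}\longrightarrow S^{jW}\otimes D.\]
Apply $\Phi$ to get a cofiber sequence of $\TT$-spectra. The representations $W'$ and $jW$ agree on $G$, so the underlying spectrum of the first term is $M(k)$. An object of $\Fun(B\TT,\cC)$ is zero as soon as its underlying object is. We obtain an equivalence
\[\Phi(S^{jW})\otimes\one\ \simeq\ \Phi(S^{jW}\otimes D)\otimes\one\qquad\text{in }\Fun(B\TT,\cC),\]
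where $\TT$ acts trivially on the left side. The right side is a $\TT$-equivariant retract of $(S^{jW}\otimes D)_{hV}\otimes\one$. It therefore suffices to show that some power of $a$ is null on $D$, as a $(\TT\times V)$-spectrum.

The representation $W'$ of $\TT\times V$ is a sum of $N=jp^k$ characters $\chi\otimes\psi$ with $\psi^p=1$. Raising each coordinate to the $p$th power gives an equivariant map $S(W')\to N\chi^p$ that is nowhere zero. Scaling this map to infinity gives a nullhomotopy of $a^N\otimes S(W')_+$. By duality, $a^N\otimes D$ is null as well.
\end{proof}

\subsection{A Finite Spectrum}
\begin{proposition}\label{finite}
If $M(k)$ vanishes in $\cC$, then some nonzero finite spectrum is Euler-nilpotent in $\cC$.
\end{proposition}
\begin{proof}
We follow \cite{arone}. Let $w=p^k$, and regard $G$ as a subgroup of $U(W)=U(w)$. Using right multiplication by $G$, define
\[F=\Phi(\Sigma^\infty_+U(w))=e_k\Sigma^\infty_+\big(U(w)/V\big).\]
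This is a retract of the suspension spectrum of a compact manifold, so it is finite. It has an action of $U(w)$ by left multiplication. For $0\le i\le w$ and $j\ge0$, set
\[F_{i,j}=(F\otimes S^{j\CC^i})_{hU(i)}.\]
Then $F_{w,j}\simeq\Phi(S^{jW})$ and $F_{0,0}=F$. In particular $F\neq0$, because $F_{hU(w)}\simeq M(k)$ is nonzero by Lemma~\ref{steinberg}.

The unit sphere of $\CC^i$ is $U(i)/U(i-1)$, and $\CC^i$ restricts to $\CC^{i-1}\oplus\CC$ on $U(i-1)$. So there are cofiber sequences
\[\Sigma^{2j}F_{i-1,j}\longrightarrow F_{i,j}\longrightarrow F_{i,j+1}.\]
All $F_{w,j}$ are Euler-nilpotent by Proposition~\ref{twist}. By descending induction on $i$, so are all $F_{i,j}$.
\end{proof}

\section{Recognizing $T(n)$-Local Categories}
In this section we bring in semiadditivity. We prove the dichotomy (Section~\ref{dichotomy}), deduce the characterization of $T(n)$-local categories (Section~\ref{characterization}), and end with the applications (Section~\ref{applications}).

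\subsection{The Dichotomy}\label{dichotomy}
\begin{theorem}\label{Bproof}
Let $\cC\in\CAlg(\Prst)$ be $1$-semiadditive. Then a nonzero finite spectrum vanishes in $\cC$ if and only if, for some $k\ge1$, an element of $\ZZ_{(p)}[\GL_k(\FF_p)]$ that is nonzero modulo $p$ acts by zero on $\one[B\FF_p^k]$.
\end{theorem}
The strategy for the main implication is as follows.
\begin{itemize}
\item We complete $\cC$ at the finite spectrum of Proposition~\ref{finite}, and aim to show that the result is zero.
\item We produce dualizable objects of uniformly bounded rank whose dimensions form an arithmetic progression with difference $-t$. This forces $t$ to be rationally nilpotent.
\item The Steinberg summand shows that $t$ is rationally invertible. So the unit is torsion, and a semiadditive power operation shows that it is zero.
\end{itemize}
We begin with the last step, which is due to Carmeli--Schlank--Yanovski.

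\begin{lemma}[\cite{teleambi}]\label{torsion}
Let $\cC\in\CAlg(\Prst)$ be $1$-semiadditive. If $\pi_0\one\otimes\QQ=0$, then $\cC=0$.
\end{lemma}
\begin{proof}
The operation $\alpha(y)=\int_{BC_p}y^p$ on $\pi_0\one$, constructed in \cite{teleambi}, satisfies
\[\alpha(y+z)=\alpha(y)+\alpha(z)+\frac{(y+z)^p-y^p-z^p}{p}.\]
Hence $\alpha(0)=0$, and $\alpha(b)=b\,\alpha(1)+(b^p-b)/p$ for integers $b\ge1$. If $p^i=0$ in $\pi_0\one$ with $i\ge1$, then
\[0=\alpha(p^i)=p^{i-1}\big(p^{i(p-1)}-1\big),\]
so $p^{i-1}=0$. By induction, $1=0$.
\end{proof}

\begin{proposition}\label{nilpotent}
Let $\cC\in\CAlg(\Prst)$ be $1$-semiadditive and satisfy the hypothesis of Proposition~\ref{vanishing}. Suppose that a finite spectrum $F$ is both faithful and Euler-nilpotent in $\cC$. Then $t=\dim\one[BC_p]$ is nilpotent in $\pi_0\one\otimes\QQ$.
\end{proposition}
\begin{proof}
Write $X=\one[BC_p]$. For $j\ge0$, define
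\[C_j=(S^{j\chi^p})_{h\TT}\otimes\one.\]
The unit circle of $\chi^p$ is $\TT/C_p$, and $\chi^p$ is trivial on $C_p$. So there are cofiber sequences
\begin{equation}\label{gysin}
\Sigma^{2j}X\longrightarrow C_j\xrightarrow{\ a\ }C_{j+1}.
\end{equation}
Choose $N\ge1$ such that $a^N\otimes F$ is null in $\Fun(B\TT,\cC)$, and let $q\colon Y_j\to C_j$ be the fiber of $a^N\colon C_j\to C_{j+N}$. Then $q\otimes F$ admits a section. By \eqref{gysin}, $Y_j$ has a filtration whose graded pieces are $N$ even suspensions of $X$.

We first show that $C_j$ is dualizable. The object $C_j\otimes F$ is a retract of $Y_j\otimes F$, so it is dualizable. For $Z\in\cC$, tensoring the map
\[\hom(C_j,\one)\otimes Z\longrightarrow\hom(C_j,Z)\]
with $F^\vee$ gives the corresponding map for $C_j\otimes F$, which is an equivalence. Since $F^\vee$ is faithful, the original map is an equivalence too.

Next we bound the rank of $C_j$. Proposition~\ref{vanishing} provides a $d$, independent of $j$, with $\Sm_d(Y_j)=0$. Let $m=m_d$. The map $q^{\otimes m}\otimes F$ admits a section, because it is a composite of $m$ maps, each obtained by tensoring $q\otimes F$ with an object. It also commutes with $s_d$, which acts by zero on its source. So $s_d$ acts by zero on $C_j^{\otimes m}\otimes F$. As $F$ is faithful,
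\[\Sm_d(C_j)=0\qquad\text{for all }j\ge0.\]

Finally we take traces. A permutation with $c$ cycles has trace $(\dim C_j)^c$ on $C_j^{\otimes m}$. The trace of $s_d$ is therefore $Q(\dim C_j)$, where $Q\in\ZZ_{(p)}[T]$ is a polynomial of degree $m$ with leading coefficient $1/h_d$, independent of $j$. Dimension is additive in cofiber sequences \cite{may,GPS}, so \eqref{gysin} gives $\dim C_j=\dim C_0-jt$. Thus
\[Q(\dim C_0-jt)=0\qquad\text{in }\pi_0\one,\text{ for all }j\ge0.\]
The $m$th finite difference of the left side with respect to $j$ is $m!\,(-t)^m/h_d$. We conclude that $m!\,t^m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bproof}]
Suppose that a nonzero finite spectrum vanishes in $\cC$. Then so does some $F(m)$, by (i). The spectrum $M(m+1)$ has type $m$, so it lies in the localizing subcategory generated by $F(m)$, by Lemma~\ref{detect} and (iii). Thus the idempotent $e_{m+1}$ acts by zero on $\one[B\FF_p^{m+1}]$.

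Conversely, suppose that there is a relation as in the statement. By Proposition~\ref{vanishing}, $M(r)$ vanishes in $\cC$ for some $r\ge2$. By Proposition~\ref{finite}, some nonzero finite spectrum $F$ is Euler-nilpotent in $\cC$.

Let $\cD=\cC^\wedge_F$. This category is $1$-semiadditive and satisfies the same relation, and $F$ is faithful and Euler-nilpotent in it. By Proposition~\ref{nilpotent}, $t$ is nilpotent in $\pi_0\one_\cD\otimes\QQ$.

On the other hand, $e_r$ acts by zero on $\one_\cD[B\FF_p^r]$, so $P_{e_r}(t)=0$ by Lemma~\ref{trace}. The constant term of $P_{e_r}$ is a nonzero rational number by Lemma~\ref{steinberg}. So $P_{e_r}(t)$ is also a unit in $\pi_0\one_\cD\otimes\QQ$, and this ring is zero. By Lemma~\ref{torsion} we have $\cD=0$, which means that $F$ vanishes in $\cC$.
\end{proof}

\subsection{The Characterization}\label{characterization}
We now sharpen Theorem~\ref{Bproof} and remove the monoidal structure.
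\begin{theorem}\label{acyclics}
Let $e\in\ZZ_{(p)}[\GL_k(\FF_p)]$ be a nonzero idempotent, and let $m$ be the type of $Y_e$. If $\cC\in\Prst$ is $1$-semiadditive and $Z\in\cC$, then
\[Y_e\otimes Z=0\quad\Longleftrightarrow\quad F(m)\otimes Z=0.\]
\end{theorem}
\begin{proof}
By Lemma~\ref{detect} and (iii), $Y_e$ lies in the localizing subcategory generated by $F(m)$. This gives the implication from right to left.

For the converse, recall that $\cC$ is a module over $\cU$. The objects of $\cU$ that annihilate $Z$ form a localizing ideal. It therefore suffices to show that $F(m)$ vanishes in $\cD=\cU/Y_e$.

A nonzero idempotent is nonzero modulo $p$. So some $F(h)$ vanishes in $\cD$, by Theorem~\ref{Bproof} and (i). Take $h$ minimal, and suppose that $h>m$. The category $\cD^\wedge_{F(h-1)}$ is nonzero by minimality, and it is $T(h-1)$-local by Lemma~\ref{local}. But $Y_e$ vanishes in it, and $K(h-1)_*Y_e\neq0$ by Proposition~\ref{ranks}. This contradicts Lemma~\ref{detect}. Hence $h\le m$, and $F(m)$ vanishes in $\cD$.
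\end{proof}

\begin{theorem}\label{Aproof}
For $\cC\in\Prst$ and $n\ge0$, the following are equivalent:
\begin{enumerate}
\item $\cC$ is $T(n)$-local.
\item $\cC$ is $1$-semiadditive, and $BC_p$ has rank $p^n$ in $\cC$.
\item $\cC$ is $1$-semiadditive, $M(n+2)$ vanishes in $\cC$, and $M(n+1)$ is faithful in $\cC$.
\end{enumerate}
Moreover, $\Sp_{T(n)}$ is initial among the objects of $\CAlg(\Prst)$ that satisfy these conditions.
\end{theorem}
\begin{proof}
A $T(n)$-local category is $1$-semiadditive by Kuhn's theorem, so we may assume throughout that $\cC$ is $1$-semiadditive. By \eqref{smithtype} and Lemma~\ref{steinberg}, the spectra $\Sm_{p^n+1}(BC_p)$ and $M(n+2)$ have type $n+1$, while $\Sm_{p^n}(BC_p)$ and $M(n+1)$ have type $n$. By Theorem~\ref{acyclics}, each of (2) and (3) then says that $F(n+1)$ vanishes and $F(n)$ is faithful. This is equivalent to (1) by Lemma~\ref{local}. The last statement holds because $\Sp_{T(n)}$ is the idempotent algebra that classifies (1).
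\end{proof}

\begin{rem}
Mitchell and Priddy split $M(k)$ as $L(k)\oplus L(k-1)$, where $L(k)$ is a desuspension of a layer in the symmetric power filtration of the sphere \cite{MP}. The Morava $E$-homology groups of the $L(k)$ are the terms of the Koszul complex of Rezk's ring of power operations \cite{rezk,BR}. Informally, then, condition (3) says that the theory of power operations in $\cC$ has homological dimension $n$.
\end{rem}
\begin{rem}
Semiadditivity enters the proof of Theorem~\ref{Bproof} only through Lemmas~\ref{trace} and~\ref{torsion}. We do not know whether the theorem holds without it.
\end{rem}

\subsection{Power Operations and Virtual Orientability}\label{applications}
Write $b_h=1+(p^h-1)/(p-1)$ for the number of orbits of $\FF_p^\times$ on $\FF_p^h$.
\begin{corollary}\label{Cproof}
Let $\cC\in\CAlg(\Prst)$ be $1$-semiadditive, and let $0\neq R\in\CAlg(\cC)$. Suppose that $S[B\Sigma_p]\simeq S^{\oplus b}$ as $S$-modules, for some faithful commutative $R$-algebra $S$. Then $b=b_n$ for some $n\ge0$, and $\Mod_R(\cC)$ is $T(n)$-local.
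\end{corollary}
\begin{proof}
The spectrum $\Sigma^\infty_+B\Sigma_p$ is the $\FF_p^\times$-invariant summand of $\Sigma^\infty_+BC_p$. So $Z_d:=\Sm_d(\Sigma^\infty_+B\Sigma_p)$ equals $Y_e$, where $e$ is the product of $s_d$ with the average of the diagonal matrices. By Proposition~\ref{ranks}, the type of $Z_d$ is the least $h$ with $b_h\ge d$.

We have $b\ge1$, since $S\ne0$ is a retract of $S[B\Sigma_p]$. The $S$-module $Z_d\otimes S\simeq\Sm_d(S^{\oplus b})$ is zero for $d=b+1$, and it is free of positive rank for $d=b$. As $S$ is faithful, $Z_{b+1}$ vanishes in $\Mod_R(\cC)$ and $Z_b$ is faithful there.

Let $n$ be the type of $Z_b$. Since $R\ne0$, Theorem~\ref{acyclics} shows that $Z_{b+1}$ has a different type. This forces $b=b_n$, and then $Z_{b+1}$ has type $n+1$. Now apply Theorem~\ref{acyclics} and Lemma~\ref{local}.
\end{proof}

When a semiadditive height is given in advance, the faithfulness conditions become redundant.
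\begin{lemma}\label{height}
Let $\cC\in\CAlg(\Prst)$ be $\infty$-semiadditive of height $n$. If a nonzero finite spectrum vanishes in $\cC$, then $\cC$ is $T(n)$-local.
\end{lemma}
\begin{proof}
We may assume $\cC\neq0$. Let $m\ge1$ be minimal such that $F(m)$ vanishes in $\cC$. Then $\cC^\wedge_{F(m-1)}$ is nonzero and $T(m-1)$-local, so it has semiadditive height $m-1$ \cite[Theorem~4.4.5]{ambiheight}. It also has height $n$, so $m=n+1$.

The same argument shows that $F(n)$ cannot vanish in any nonzero category in $\CAlg(\Prst)$ of height $n$. Hence $\cC/F(n)=0$, so $F(n)\otimes\one$ generates $\cC$ as a localizing ideal and $F(n)$ is faithful. We conclude by Lemma~\ref{local}.
\end{proof}

\begin{corollary}\label{Dproof}
Let $n\ge0$.
\begin{enumerate}
\item $\tsadi_n/Y_e\simeq\Sp_{T(n)}$ whenever $Y_e$ has type greater than $n$. In particular, this holds for $Y_e=M(n+2)$.
\item $\widehat{\tsadi}_n\simeq\Sp_{T(n)}$ if and only if $BC_p$ has rank at most $d$ in $\widehat{\tsadi}_n$ for some $d$.
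\item The conditions of (2) hold for $n=1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The category $\tsadi_n/Y_e$ is initial among the objects of $\CAlg(\Prst)$ that have height $n$ and in which $Y_e$ vanishes. Such a category is $T(n)$-local by Theorem~\ref{Bproof} and Lemma~\ref{height}. Conversely, a $T(n)$-local category has height $n$, and $Y_e$ vanishes in it by Lemma~\ref{detect}. This proves (1).

For (2), one direction follows from Theorem~\ref{Aproof}. If $BC_p$ has rank at most $d$ in $\widehat{\tsadi}_n$, then this category is $T(n)$-local by Theorem~\ref{Bproof} and Lemma~\ref{height}, so it receives a map from $\Sp_{T(n)}$. There is also a map in the other direction, because $\Sp_{T(n)}$ is virtually $\FF_p$-orientable \cite[Proposition~7.27]{fourier}. The two universal properties show that these maps are inverse to each other.

For (3), virtual orientability at height $1$ provides a faithful commutative algebra $S$ and a Fourier isomorphism $S[C_p]\simeq S^{BC_p}$. By semiadditivity, $S[BC_p]$ is then free of rank $p$. Hence $\Sm_{p+1}(BC_p)\otimes S=0$, and $BC_p$ has rank at most $p$.
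\end{proof}

\end{document}
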